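\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\der}{\mathrm{der}}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\wt}{\widetilde}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

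\title[Compact subvarieties of Shimura varieties]{Compact subvarieties and the boundary of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a non-compact Shimura variety whose group is simple over $\Q$. We prove that the closure of a Hodge generic subvariety of $S$ meets every subvariety of the Baily--Borel boundary of complementary dimension. We deduce the largest dimension of a compact subvariety through a very general point of an arbitrary Shimura variety. In the simple non-compact case, it is one less than the codimension of the boundary.

We then describe, in terms of special subvarieties, all the compact subvarieties which are maximal for inclusion. This answers a question of Grushevsky, Mondello, Salvati Manni and Tsimerman. In $\cA_g$, those which are not special are isogenous to the product of a compact special subvariety and a Hodge generic subvariety of a Hilbert--Siegel variety. The proof combines the Ax--Schanuel theorem with the equidistribution of closed horospheres.
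\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(G,D)$ be a connected Shimura datum with $G$ adjoint, and let $\Gamma\subset G(\Q)^+$ be an arithmetic subgroup. We call $S=\Gamma\backslash D$ a Shimura variety, whether or not $\Gamma$ is a congruence subgroup. It is open in its Baily--Borel compactification $S^*$, and the boundary $\partial S=S^*\setminus S$ usually has large codimension. There are therefore two evident sources of compact subvarieties of $S$: the compact special subvarieties, and the linear sections of $S^*$ which are small enough to miss $\partial S$.

For the moduli space $\cA_g$ of principally polarized abelian varieties, Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST} computed the largest dimension of a compact subvariety. They asked for a description of all the maximal compact subvarieties of $\cA_g$, and observed that this is tied to the dimension problem for other Shimura varieties. We treat both problems in general.

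\begin{question}
How large can a compact subvariety through a very general point of $S$ be? Which compact subvarieties of $S$ are contained in no larger one?
\end{question}

Throughout the paper, subvarieties are algebraic, closed and irreducible. A subvariety $X\subset S$ is \emph{Hodge generic} if it lies in no strict special subvariety, and $X^*$ denotes its closure in $S^*$. We say that $S$ is \emph{simple} if $G$ is simple over $\Q$. Our answers follow from an intersection theorem.

\begin{theorem}\label{t:main}
Let $S$ be a simple Shimura variety, $X\subset S$ a Hodge generic subvariety and $Y$ a subvariety of $\partial S$. If $\dim X+\dim Y\geq \dim S$, then $X^*\cap Y\neq\emptyset$.
\end{theorem}

Thus $X^*$ meets the boundary as a linear section of the same dimension would. No assumption is made on $Y$ or on the level $\Gamma$.

\begin{remark}
General linear sections show that the inequality is sharp. The compact special subvarieties of $\cA_g$ of dimension about $g^2/16$ described in \cite{GMST} show that $X$ has to be Hodge generic. Simplicity is needed as well, as one sees from $X=\{x\}\times\cA_1\subset\cA_1\times\cA_1$ with $x$ not a CM point.
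\end{remark}

\subsection{Compact subvarieties}

When $S$ is simple and non-compact, let $c(G)$ be the codimension of $\partial S$ in $S^*$. For $S$ simple, put
\[
\mu(G)=\begin{cases}\dim S&\text{if $S$ is compact},\\ c(G)-1&\text{otherwise.}\end{cases}
\]
In general, let $\mu(G)$ be the sum of these numbers over the $\Q$-simple factors of $G$.

\begin{theorem}\label{t:dim}
For every Shimura variety $S$, the largest dimension of a compact Hodge generic subvariety of $S$ is $\mu(G)$. This is also the largest dimension of a compact subvariety through a very general point of $S$.
\end{theorem}

Here are some values. The first line with $d=1$ is \cite[Theorem A]{GMST}.

\medskip
\begin{center}
\begin{tabular}{p{10.5cm}|c}
Group & $\mu(G)$\\ \hline
$\Sp_{2m}$ over a totally real field of degree $d$ & $dm-1$\\
Isotropic Hermitian form of rank $m$, CM field of degree $2d$ & $d(m-1)-1$\\
Rational quadratic form of signature $(2,m)$, $m\geq5$ & $m-2$\\
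Isotropic skew-Hermitian form of rank $m\geq3$ over a definite quaternion $\Q$-algebra & $2m-4$\\
Form of $E_{7(-25)}$ of $\Q$-rank $3$ & $16$
\end{tabular}
\end{center}
\medskip

Every subvariety is Hodge generic in some special subvariety, so Theorem \ref{t:dim} constrains all compact subvarieties. Call a compact subvariety \emph{maximal} if no other compact subvariety contains it. For a special subdomain $D_H\subset D$ with generic Mumford--Tate group $H$, write $\mu(H)=\mu(H^{\mathrm{ad}})$. If $D_H\subset D_{H'}$ and $H'_j$ is a $\Q$-simple factor of $H'^{\,\mathrm{ad}}$, let $\mu_j(H)$ be the contribution to $\mu(H)$ of those $\Q$-simple factors of $H^\der$ which have non-trivial image in $H'_j$.

\begin{theorem}\label{t:max}
A compact subvariety $X\subset S$ with generic Mumford--Tate group $H$ is maximal if and only if the following two conditions hold:
\begin{enumerate}
\item $\dim X=\mu(H)$;
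\item there is no special subdomain $D_{H'}\supset D_H$ such that $\mu(H')>\mu(H)$ and $\mu_j(H)\leq\mu(H'_j)$ for all $j$.
\end{enumerate}
\end{theorem}

In particular, whether $X$ is maximal depends only on its dimension and on its special closure.

\subsection{Applications}

\subsubsection{Maximal compact subvarieties of $\cA_g$}

For $\cA_g$ the criterion can be made explicit. A \emph{Hilbert--Siegel subvariety} of $\cA_h$ is a special subvariety attached to $\Res_{E/\Q}\Sp_{2m}$ in its standard representation, where $E$ is totally real and $m[E:\Q]=h$. The case $E=\Q$ is allowed. When the abelian varieties parameterized by $X$ split up to isogeny, a factor of dimension $k\geq 1$ sweeps out a subvariety of $\cA_k$, which we call a \emph{factor of genus $k$} of $X$. We count $X$ itself among its factors. Precise definitions are given in Section \ref{s:siegel}.

\begin{theorem}\label{t:siegel}
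Let $X$ be a compact subvariety of $\cA_g$.
\begin{enumerate}
\item Suppose that $X$ is special. Then $X$ is maximal if and only if it is maximal among compact special subvarieties and each of its factors of genus $k$ has dimension at least $k-1$.
\item Suppose that $X$ is not special. Then $X$ is maximal if and only if it is isogenous to a product $Y\times Z\subset\cA_h\times\cA_{g-h}$, with $1\leq h\leq g$, such that:
\begin{itemize}
\item $Y$ is a compact Hodge generic subvariety of dimension $h-1$ of a Hilbert--Siegel subvariety of $\cA_h$;
\item $Z$ is maximal among compact special subvarieties of $\cA_{g-h}$, and each of its factors of genus $k$ has dimension at least $k$.
\end{itemize}
\end{enumerate}
\end{theorem}

For instance, every compact Hodge generic divisor in a Hilbert modular variety of dimension $g$ is a maximal compact subvariety of $\cA_g$.

\begin{remark}
We do not enumerate the compact special subvarieties which appear in this statement. That is a problem about anisotropic $\Q$-subgroups of $\Sp_{2g}$, and those of largest dimension are studied in \cite{GMST}.
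\end{remark}

\subsubsection{Degenerations of abelian varieties}

Taking $Y=\cA_{g-r}^*$ in Theorem \ref{t:main} gives the exact number of moduli which forces a degeneration of toric rank at least $r$.

\begin{corollary}
Let $1\leq r\leq g$. The closure of a Hodge generic subvariety of $\cA_g$ of dimension at least $rg-\frac{r(r-1)}2$ meets $\cA^*_{g-r}$. This bound is optimal.
\end{corollary}

\subsubsection{A B\'ezout property}

Applying Theorem \ref{t:main} twice, we obtain a statement about pairs of subvarieties which holds at every level.

\begin{corollary}\label{c:bezout}
Let $S$ be simple and non-compact, and let $X_1,X_2\subset S$ be Hodge generic subvarieties. If $\dim X_1+\dim X_2\geq\dim S+c(G)$, then $X_1^*\cap X_2^*\neq\emptyset$.
\end{corollary}

\subsection{Related work}

Earlier bounds for compact subvarieties came from characteristic classes, see Keel--Sadun \cite{KS} for $\cA_g$ and van der Geer--Katsura \cite{GK} for K3 surfaces. The closest work to ours is \cite{GMST}. We take from it the idea of moving a product of a modular curve and a smaller Shimura variety until its intersection with $X$ dominates the modular curve. That paper bounds by $g-1$ the dimension of a compact Hodge generic subvariety of an indecomposable non-compact special subvariety of $\cA_g$. It also places every compact subvariety of $\cA_g$ inside a product with a compact special factor. By Theorem \ref{t:dim} and Proposition \ref{p:codim}, the bound $g-1$ is attained only by Hilbert--Siegel varieties.

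Perturbing a real translate which meets $X$ transversally into a rational one is the standard way of producing Hodge loci, see Colombo--Pirola \cite{CP}, Chai \cite{Chai}, Tayou--Tholozan \cite{TT} and Baldi--Klingler--Ullmo \cite{BKU}. The use of the Ax--Schanuel theorem to find the real translate is due to Khelifa--Urbanik \cite{KU} and Eterovi\'c--Scanlon \cite{ES}. Proposition \ref{p:isolated} is a variant of their results.

An arbitrary rational translate would only show that $X^*$ meets some Hecke translate of $Y$. To reach $Y$ itself, we use only translates which do not move $Y$. These are still dense, because closed horospheres equidistribute as they expand.

\subsection{Organization of the paper}

Section \ref{s:proper} produces isolated intersection points from the Ax--Schanuel theorem. In Section \ref{s:boundary} we attach a family of modular curves to a rational boundary component and prove the density of its admissible translates. Theorem \ref{t:main} is proved in Section \ref{s:proof}, Theorems \ref{t:dim} and \ref{t:max} in Section \ref{s:compact}, and Theorem \ref{t:siegel} in Section \ref{s:siegel}.

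\section{Isolated intersection points}\label{s:proper}

We first fix our conventions on special subvarieties, for which \cite{Moonen} is a general reference. We write $\pi:D\to S$ for the quotient map and $n=\dim S$.

\subsection{Special subvarieties}\label{ss:special}

A point $x\in D$ is a homomorphism $h_x$ from the Deligne torus to $G_\R$. Its Mumford--Tate group $\MT(x)$ is the smallest $\Q$-subgroup of $G$ through which $h_x$ factors.

A \emph{branch} of a subvariety $X\subset S$ is an irreducible analytic component $\wt X$ of $\pi^{-1}(X)$. Outside a countable union of strict analytic subsets of $\wt X$, the group $\MT(x)$ is equal to a fixed group $H$, the \emph{generic Mumford--Tate group}. The branch lies in the \emph{special subdomain} $D_H=H(R)^+x$, where $R=\R$. The subvariety $X$ is special if $\wt X=D_H$, and Hodge generic if $H=G$. A special subvariety is compact if and only if $H^\der$ is anisotropic over $\Q$.

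Let $D_H$ be any special subdomain, with generic Mumford--Tate group $H$. The decomposition $H^{\mathrm{ad}}=\prod H_i$ into $\Q$-simple factors gives $D_H=\prod D_i$. For small enough arithmetic groups $\Gamma_i\subset H_i(\Q)^+$, the inclusion $D_H\subset D$ induces a finite morphism
\[
\iota:\prod_i S_i\longrightarrow S,\qquad S_i=\Gamma_i\backslash D_i .
\]
Suppose that $X$ is compact and that $\wt X\subset D_H$. Then $\wt X$ is a branch of a component of $\iota^{-1}(X)$. This component projects onto compact subvarieties $X_i\subset S_i$, which we call the \emph{projections} of $X$. If $H$ is the generic Mumford--Tate group of $\wt X$, each $X_i$ is Hodge generic in $S_i$.

\subsection{The Ax--Schanuel theorem}

A \emph{weakly special subdomain} of $D$ is an orbit $M(\R)^+x$, where $M\subset G$ is a connected semisimple $\Q$-subgroup normalized by $\MT(x)$. The group $M$ is then normalized by the Mumford--Tate group of every point of the orbit. The orbit is open in an algebraic subvariety of the compact dual of $D$.

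We use the following form of the theorem of Mok--Pila--Tsimerman. It is obtained by applying \cite[Theorem 1.1]{MPT} to the Shimura variety uniformized by $\Omega$.

\begin{theorem}\label{t:AS}
Let $U\subset D$ be an irreducible locally closed analytic subset, and let $\Omega$ be a weakly special subdomain of minimal dimension containing $U$. Then
\[
\dim U^\Zar+\dim\pi(U)^\Zar\geq\dim U+\dim\Omega,
\]
where the Zariski closures are taken in the compact dual of $D$ and in $S$ respectively.
\end{theorem}

\begin{proposition}\label{p:isolated}
Let $S$ be simple, and let $\wt X$ be a branch of a Hodge generic subvariety $X$ of positive dimension. Let $A\subset D$ be a locally closed complex submanifold such that
\[
\dim X+\dim\pi(A)^\Zar\leq n,
\]
and let $a\in A$. Then there exists $g\in G(\R)^+$ such that $ga$ is a smooth point of $\wt X$ and an isolated point of $\wt X\cap gA$.
\end{proposition}

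\begin{proof}
The group $G$ has countably many $\Q$-automorphisms, and $\dim X>0$. We can therefore choose a smooth point $x\in\wt X$ with $\MT(x)=G$ and $h_x\neq\theta\circ h_a$ for every $\Q$-automorphism $\theta$. Take any $g\in G(\R)^+$ with $ga=x$.

Suppose that $x$ is not isolated in $\wt X\cap gA$. Then the set
\[
\{(x',a')\in\wt X\times A : x'=ga'\}
\]
contains an irreducible locally closed analytic set $U$ of positive dimension through $(x,a)$. Let $\Omega=M(\R)^+(x,a)$ be a weakly special subdomain of $D\times D$ of minimal dimension containing $U$.

The first projection of $M\subset G\times G$ is normalized by $\MT(x)=G$. It is non-trivial, since the first projection is injective on $U$. Hence it is equal to $G$. It follows that $M\cap(G\times1)$ is a normal $\Q$-subgroup of $G$. As $G$ is adjoint and $\Q$-simple, this subgroup is $1$ or $G$.

If it is $1$, the second projection is injective on $M$. By comparing dimensions, both projections are isomorphisms, so $M=\{(\theta(m),m)\}$ for a $\Q$-automorphism $\theta$. Since $G$ has trivial center, this subgroup is its own normalizer in $G\times G$. It therefore contains $\MT(x,a)$, and $h_x=\theta\circ h_a$. This contradicts the choice of $x$.

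Thus $M=G\times M_2$ and $\Omega=D\times\Omega_2$ with $\Omega_2$ weakly special. Now $U$ lies in the graph of $g$ over $\Omega_2$, so $\dim U^\Zar\leq\dim\Omega_2$. The image of $U$ in $S\times S$ lies in $X\times\pi(A)^\Zar$, which has dimension at most $n$. Theorem \ref{t:AS}, applied to $S\times S$, gives
\[
\dim\Omega_2+n\geq\dim U+n+\dim\Omega_2 .
\]
This contradicts $\dim U>0$.
\end{proof}

\section{Modular curves and boundary components}\label{s:boundary}

In this section $G$ is $\Q$-simple and $F\neq D$ is a rational boundary component. We construct modular curves with a cusp at each point of $F$, and show that they can be moved almost freely while their cusps stay fixed in $S^*$.

\subsection{Structure of a boundary component}

Let $D^*$ be the union of $D$ and its rational boundary components, with the Satake topology. The group $G(\Q)^+$ acts on $D^*$ by homeomorphisms, and $S^*=\Gamma\backslash D^*$ by \cite{BB}. We write $S_F$ for the image of $F$, which is a locally closed algebraic subset of $S^*$. The boundary $\partial S$ is a finite union of such strata.

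Let $P$ be the maximal parabolic $\Q$-subgroup normalizing $F$, let $W$ be its unipotent radical, and let $\HH$ be the upper half-plane. Fix a base point $o\in D$. We recall the following facts from \cite[Chapter III, \S\S3--4 and \S6]{AMRT}.

\begin{itemize}
\item[(B1)] The pair $(F,o)$ determines a homomorphism $\varphi:\SL_{2,\R}\to G_\R$ and a $\varphi$-equivariant holomorphic embedding $f:\HH\to D$ with $f(i)=o$. The homomorphism $h_o$ takes values in $\varphi(\SL_2)\cdot N$, where $N$ is the connected centralizer of $\varphi(\SL_2)$. Replacing $o$ by $po$, with $p\in P(\R)^+$, conjugates $\varphi$ by $p$.

\item[(B2)] The cocharacter $w(t)=\varphi(\mathrm{diag}(t,t^{-1}))$ defines a grading $\fg_\R=\bigoplus_{k=-2}^2\fg_k$. Its centralizer $L$ is a Levi subgroup of $P_\R$. The Lie algebra of $W_\R$ is $\fg_1\oplus\fg_2$, with center $\fg_2$. Moreover,
\[
\dim_\C D-\dim_\C F=\dim_\R\fg_2+\tfrac12\dim_\R\fg_1 .
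\]

\item[(B3)] The group $L(\R)^+$ is the product of two commuting connected subgroups $G_h$ and $G_\ell$, where we include the compact factors in $G_\ell$. The group $G_h$ is semisimple and acts trivially on $\fg_2$. The $G_\ell$-orbit of $e=d\varphi\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ is open in $\fg_2$, and the stabilizer of $e$ in $G_\ell$ fixes $o$. The groups $W(\R)$ and $G_\ell\supset w(\R_{>0})$ act trivially on $F$.

\item[(B4)] For $x$ in the complex submanifold $G_ho$, the limit $\lambda(x)=\lim_{t\to\infty}w(t)x$ exists in $D^*$. The map $\lambda$ is a $G_h$-equivariant biholomorphism from $G_ho$ onto $F$.
\end{itemize}

\begin{lemma}\label{l:rational}
The base point can be chosen so that $\varphi$ is defined over $\Q$ and $L$ is any given Levi $\Q$-subgroup of $P$.
\end{lemma}

\begin{proof}
The Levi subgroups of $P_\R$ are conjugate under $W(\R)$. By (B1), we can move $o$ so that $L$ is the given one. The filtration by the subspaces $\fg_{\geq k}$ is defined over $\Q$: its terms are $\mathrm{Lie}\,W$, the center of $\mathrm{Lie}\,W$, and their orthogonals for the Killing form. The element $dw(1)$ is the only element of $\mathrm{Lie}\,L$ which acts by $k$ on $\fg_{\geq k}/\fg_{\geq k+1}$ for all $k$. It is therefore rational.

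By (B3), moving $o$ by an element of $G_\ell$ makes $e$ rational and does not change $w$. The third element of an $\mathfrak{sl}_2$-triple is the unique solution of a linear system determined by the first two, so it is rational as well.
\end{proof}

\subsection{A family of modular curves}

Choose $o$ as in Lemma \ref{l:rational}. Then $N$ is a reductive $\Q$-subgroup of $G$, equal to the connected stabilizer of $e$ in $L$. By (B3), we have $G_h\subset N^\der(\R)^+$ and $N(\R)^+o=G_ho$. Hence $\lambda$ identifies $F$ with the symmetric space of $N^\der$. Define
\[
j:\HH\times F\longrightarrow D,\qquad j(\tau,\lambda(zo))=z\,f(\tau)\quad\text{for }z\in N(\R)^+.
\]
This is well defined, because an element of $N(\R)^+$ which fixes $o$ fixes $f(\HH)$ pointwise. The map $j$ is equivariant for the $\Q$-homomorphism $\SL_2\times N^\der\to G$. It is holomorphic in each variable, hence holomorphic.

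Call an element of $G(\Q)^+$ \emph{admissible} if it has the form
\[
\gamma\,u\,w(t),\qquad\gamma\in\Gamma,\quad u\in W(\Q),\quad t\in\Q_{>0}.
\]

\begin{proposition}\label{p:family}
Let $g$ be admissible. There are arithmetic quotients $C=\Gamma_1\backslash\HH$ and $T=\Gamma_2\backslash F$ such that $g\circ j$ induces a morphism of projective varieties
\[
J_g:C^*\times T^*\longrightarrow S^* .
\]
Its restriction to $\{\infty\}\times T$ is the map $T\to S_F$ induced by the identity of $F$, and has finite fibers.
\end{proposition}

\begin{proof}
Choose torsion-free arithmetic subgroups $\Gamma_1\subset\SL_2(\Q)$ and $\Gamma_2\subset N^\der(\Q)^+$ with $g\varphi(\Gamma_1)\Gamma_2g^{-1}\subset\Gamma$. Then $g\circ j$ descends to $C\times T$. A holomorphic map between arithmetic quotients which is induced by a $\Q$-homomorphism extends to a morphism between their Baily--Borel compactifications \cite{Satake,KK}. This gives $J_g$.

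For $y=\lambda(zo)$ we have $j(is^2,y)=w(s)zo$, which tends to $y$ as $s\to\infty$ by (B4). So $J_g(\infty,y)$ is the class of $gy$. Since $u$ and $w(t)$ act trivially on $F$, this is the class of $y$. The fibers of $T\to S_F$ are algebraic and countable, hence finite.
\end{proof}

\subsection{Density of admissible elements}

The following consequence of the equidistribution of expanding horospheres is all that we need. We include its proof, which is the mixing argument of Margulis, see \cite{EM}.

\begin{proposition}\label{p:dense}
The admissible elements are dense in $G(\R)^+$.
\end{proposition}

\begin{proof}
Since $G$ is $\Q$-simple and isotropic, $G(\R)^+$ has no compact factor and $\Gamma$ is an irreducible lattice. By the Howe--Moore theorem \cite{HM}, the right action of $w(\R_{>0})$ on $\Gamma\backslash G(\R)^+$ is mixing.

Let $\cU\subset G(\R)^+$ be open and non-empty. Let $O=\exp(B_{-2}+B_{-1})\,O_L$, where $B_k$ is a ball around $0$ in $\fg_k$ and $O_L$ is an open neighborhood of $1$ in $L(\R)^+$. Then $w(t)^{-1}Ow(t)\subset O$ for $0<t\leq1$, and $W(\R)\,O$ is open in $G(\R)^+$. If $O$ is small enough, there is a non-empty open set $\cU'$ with $\cU'O^{-1}\subset\cU$.

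By mixing, for small $t>0$ there are $\gamma\in\Gamma$, $u\in W(\R)$ and $q\in O$ such that $\gamma uq\,w(t)\in\cU'$. Then
\[
\gamma u\,w(t)=\gamma uq\,w(t)\cdot\big(w(t)^{-1}q\,w(t)\big)^{-1}\in\cU .
\]
Finally, $W(\Q)$ is dense in $W(\R)$, so we may take $u$ and $t$ rational.
\end{proof}

\section{Intersection with the boundary}\label{s:proof}

We now combine the two previous sections.

\begin{proof}[Proof of Theorem \ref{t:main}]
We may assume that $X\neq S$. After replacing $Y$ by a subvariety, we may also assume that $\dim Y=k$, where $k=n-\dim X\geq1$. Note that $\dim X>0$, since $\dim Y<n$.

Let $F$ be a rational boundary component such that $Y_0=Y\cap S_F$ is dense in $Y$, and use the notation of Section \ref{s:boundary}. For admissible $g$, let $Y_g$ be the preimage of $Y_0$ under the map $T\to S_F$ of Proposition \ref{p:family}. It is an algebraic set of dimension $k$. Choose a locally closed complex submanifold $\Sigma\subset F$ of dimension $k$ whose image lies in $Y_0$, and a point $y\in\Sigma$.

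\medskip
\emph{Step 1: an isolated intersection point.}
Put $A=j(i,\Sigma)$. Then $\pi(A)\subset J_1(\{i\}\times Y_1)$, so $\dim\pi(A)^\Zar\leq k$. Let $\wt X$ be a branch of $X$. By Proposition \ref{p:isolated}, there is $g_0\in G(\R)^+$ such that $x=g_0j(i,y)$ is a smooth point of $\wt X$ and is isolated in $\wt X\cap g_0A$.

\medskip
\emph{Step 2: stability.}
Let $\Phi=(\Phi_1,\dots,\Phi_k)$ be local equations for $\wt X$ near $x$. The holomorphic map $y'\mapsto\Phi(g_0j(i,y'))$, from a neighborhood of $y$ in $\Sigma$ to $\C^k$, has an isolated zero at $y$. Its topological degree on a small sphere around $y$ is therefore positive. Any map which is uniformly close to it on the enclosed ball also has a zero. Hence there are open neighborhoods $\cU$ of $g_0$ in $G(\R)^+$ and $B$ of $i$ in $\HH$ such that
\begin{equation}\label{e:stable}
g\,j(\tau,\Sigma)\cap\wt X\neq\emptyset\qquad\text{for all }g\in\cU,\ \tau\in B.
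\end{equation}

\emph{Step 3: passing to the cusp.}
By Proposition \ref{p:dense}, the set $\cU$ contains an admissible element $g$. Let $Y_g^*$ be the closure of $Y_g$ in $T^*$, and consider the projective algebraic set
\[
I=\{(\tau,y')\in C^*\times Y_g^* : J_g(\tau,y')\in X^*\}.
\]
Its image in the irreducible curve $C^*$ is Zariski closed. By \eqref{e:stable} it contains the image of $B$, so it is all of $C^*$. In particular $J_g(\infty,y')\in X^*$ for some $y'\in Y_g^*$.

By Proposition \ref{p:family}, $J_g$ maps $\{\infty\}\times Y_g$ into $Y_0$. By continuity it maps $\{\infty\}\times Y_g^*$ into $Y$. Thus $J_g(\infty,y')\in X^*\cap Y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:bezout}]
Write $c=c(G)$, and let $Z$ be a component of $\partial S$ of dimension $n-c$. The assumption implies that $m=\dim X_2-c$ is non-negative. Suppose that $X_2^*\cap Z$ is empty or has dimension less than $m$. Then the intersection of $Z$ with $m$ general hyperplanes misses $X_2^*$ and has dimension $n-\dim X_2$, which contradicts Theorem \ref{t:main}. So $X_2^*\cap Z$ has a component $Y$ with $\dim Y\geq m\geq n-\dim X_1$. By Theorem \ref{t:main} again, $X_1^*$ meets $Y$.
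\end{proof}

\section{Compact subvarieties}\label{s:compact}

Theorem \ref{t:main} provides the upper bounds in this section. The lower bounds come from hypersurface sections.

\subsection{The maximal dimension}

\begin{lemma}\label{l:enlarge}
Let $S$ be simple. Every compact subvariety $X\subset S$ with $\dim X\leq\mu(G)$ is contained in a compact subvariety of dimension $\mu(G)$.
\end{lemma}

\begin{proof}
We may assume that $S$ is not compact. Write $c=c(G)$ and embed $S^*$ in a projective space. We choose hypersurfaces $Q_1,\dots,Q_{n-c+1}$ containing $X$, such that $Q_i$ contains no component of
\[
S^*\cap Q_1\cap\dots\cap Q_{i-1}\qquad\text{or of}\qquad\partial S\cap Q_1\cap\dots\cap Q_{i-1}.
\]
This is possible because $X$ is closed in $S^*$ and contains none of these components. Indeed, those of the first set have dimension $n-i+1\geq c>\dim X$, and those of the second are disjoint from $X$.

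Since $\dim\partial S=n-c$, the intersection of $S^*$ with all the $Q_i$ misses $\partial S$. It has pure dimension $c-1$, and one of its components contains $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dim}]
Let $X\subset S$ be compact and Hodge generic. If $S$ is simple and non-compact, then $X=X^*$ misses a subvariety of $\partial S$ of codimension $c(G)$ in $S^*$. Theorem \ref{t:main} gives $\dim X\leq c(G)-1$.

In general, the projections $X_i$ of $X$ to the simple factors of $S$ are compact and Hodge generic, so
\begin{equation}\label{e:sum}
\dim X\leq\sum_i\dim X_i\leq\sum_i\mu(G_i)=\mu(G).
\end{equation}

Conversely, Lemma \ref{l:enlarge}, applied in each factor, gives a compact subvariety of dimension $\mu(G)$ through any point of $S$. A very general point has Mumford--Tate group $G$, and every subvariety through such a point is Hodge generic.
\end{proof}

\subsection{Maximality for inclusion}

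\begin{proof}[Proof of Theorem \ref{t:max}]
Fix a branch $\wt X\subset D_H$. By Theorem \ref{t:dim}, the projections of $X$ satisfy $\dim X_i\leq\mu(H_i)$. Enlarging each of them by Lemma \ref{l:enlarge} and taking the product, we see that $X$ lies in a compact subvariety of dimension $\mu(H)$. So condition (1) is necessary, and we assume it from now on.

The inequalities \eqref{e:sum}, written for $H$, are then equalities. Hence $\wt X=\prod\wt X_i$, where $\wt X_i\subset D_i$ has dimension $\mu(H_i)$. Let $D_{H'}=\prod D'_j$ be a special subdomain containing $D_H$. The map $\prod D_i\to D_j'$ is equivariant for $H^\der\to H'_j$. It is constant along the factors with trivial image, and it is an immersion on the product of the other ones. Therefore the $j$-th projection of $X$ relative to $D_{H'}$ has dimension $\mu_j(H)$.

Suppose that $D_{H'}$ violates condition (2). Enlarging these projections by Lemma \ref{l:enlarge}, we get a compact subvariety of dimension $\mu(H')>\dim X$ which contains $X$. So $X$ is not maximal.

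Conversely, suppose that $X\subsetneq X'$ with $X'$ compact. Choose a branch $\wt X'\supset\wt X$ and let $H'$ be its generic Mumford--Tate group, so that $D_{H'}\supset D_H$. The projections of $X$ lie in those of $X'$. Theorem \ref{t:dim} gives
\[
\mu_j(H)\leq\dim X'_j\leq\mu(H'_j)\qquad\text{and}\qquad\mu(H')\geq\dim X'>\mu(H).
\]
So condition (2) fails.
\end{proof}

\section{The Siegel case}\label{s:siegel}

For a symplectic $\Q$-vector space $(V,\psi)$ of dimension $2g$, let $\HH(V)$ be its Siegel space, so that $\cA_g$ is an arithmetic quotient of $\HH(V)$. An orthogonal decomposition $V=V'\oplus V''$ gives an embedding $\HH(V')\times\HH(V'')\subset\HH(V)$, which induces a finite morphism between suitable arithmetic quotients.

We say that $X$ is \emph{isogenous to} $X'\times X''$ if, for such a decomposition, a branch of $X$ is the product of a branch of $X'$ and a branch of $X''$. If $X$ is compact and $\wt X\subset\HH(V')\times\HH(V'')$ with $\dim V'=2k>0$, the projection to $\HH(V')$ defines a compact subvariety of $\cA_k$. This is what we call a \emph{factor of genus $k$}. It is special if $X$ is. These notions depend on a choice of symplectic bases only through Hecke correspondences, which preserve all the properties considered here.

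In this section, Mumford--Tate groups are taken inside $\GSp(V)$.

\subsection{The codimension of the boundary}

Let $H$ be the generic Mumford--Tate group of a special subdomain of $\HH(V)$, and let $M$ be an isotropic $\Q$-simple factor of $H^\der$. All the simple factors of $M_\R$ are non-compact. Let $V_M$ be the orthogonal complement of the space of invariants $V^M$. The next lemma is classical, and goes back to Satake's study of symplectic embeddings.

\begin{lemma}\label{l:split}
The other $\Q$-simple factors of $H^\der$ act trivially on $V_M$. On each irreducible constituent of $V_M\otimes\C$, exactly one simple factor of $M_\C$ acts non-trivially.
\end{lemma}

\begin{proof}
An irreducible constituent of $V_\C$ is a tensor product of representations of the simple factors of $H^\der_\C$. The Hodge cocharacter has a non-zero component in each factor which is non-compact over $\R$. If two such factors acted non-trivially on the same constituent, this cocharacter would have at least three weights on $V_\C$, whereas it has two. This proves the second claim.

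Suppose that $M$ and another $\Q$-simple factor $M'$ both act non-trivially on a constituent. After applying an automorphism of $\C$, we may assume that a non-compact factor of $M'_\R$ does so. This gives the same contradiction.
\end{proof}

\begin{proposition}\label{p:codim}
We have $c(M)\leq\frac12\dim V_M$. If equality holds, then $M=\Res_{E/\Q}\Sp_E(V_M)$ for a totally real field $E$ of self-adjoint endomorphisms of $V_M$.
\end{proposition}

\begin{proof}
We may assume that $V=V_M$. Let $\mathbf T$ be a maximal $\Q$-split torus of $M$. By \cite[\S2]{BB}, its root system has type $C_s$ or $BC_s$. Write $\pm2\varepsilon_1,\dots,\pm2\varepsilon_s$ for the long roots.

Apply Lemma \ref{l:rational} to the $b$-th standard maximal parabolic subgroup and its standard Levi subgroup. Since $\SL_2$ is simply connected, we get $\varphi_b:\SL_2\to M$ defined over $\Q$. By (B2), its cocharacter $w_b$ satisfies $\langle\varepsilon_i,w_b\rangle=1$ for $i\leq b$ and $\langle\varepsilon_i,w_b\rangle=0$ for $i>b$.

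\medskip
\emph{Step 1: the weights of $\mathbf T$.}
By (B1), the Hodge cocharacter at a suitable point is the sum of a non-zero element of $d\varphi_b(\mathfrak{sl}_2)_\C$ and an element which centralizes $\varphi_b(\SL_2)$. It has only two weights, so $V$ is a sum of trivial and standard representations of $\SL_2$. Thus the weights of $w_b$ on $V$ lie in $\{-1,0,1\}$.

The set of weights $\sum a_i\varepsilon_i$ of $\mathbf T$ on $V$ is stable under signed permutations. Using $w_1$ we find that the $a_i$ are integers, and using $w_s$ that $\sum|a_i|\leq1$. So the only non-zero weights are the $\pm\varepsilon_i$.

From now on, let $V=V_{-1}\oplus V_0\oplus V_1$ and $\fm=\bigoplus\fm_k$ be the gradings over $\Q$ defined by $w_1$, and let $L$ be the centralizer of $w_1$ in $M$. The torus $\mathbf T$ acts on $V_{-1}$ by the character $-\varepsilon_1$. Every $\Q$-split torus of $L$ is conjugate under $L(\Q)$ to a subtorus of $\mathbf T$, so it acts on $V_{-1}$ by scalars.

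\medskip
\emph{Step 2: the inequality.}
We claim that, for $k\in\{1,2\}$, every non-zero $\xi\in\fm_k$ is injective on $V_{-1}$. By the graded Jacobson--Morozov theorem, there is a rational $\mathfrak{sl}_2$-triple $(\xi,\eta,\xi^-)$ with $\eta\in\fm_0$ and $\xi^-\in\fm_{-k}$. By Step 1, $\eta$ acts on $V_{-1}$ by a scalar. As $\xi^-V_{-1}=0$, all non-zero vectors of $V_{-1}$ are lowest weight vectors of the same weight. Hence $\xi$ is either injective or zero on $V_{-1}$.

In the second case, $\xi V=\xi V_0\subset V_1$ and $\psi(\xi V,V_{-1})=-\psi(V,\xi V_{-1})=0$. Since $\psi$ pairs $V_1$ and $V_{-1}$ perfectly, this forces $\xi=0$. The claim follows.

Fix a non-zero $v\in V_{-1}$. By the claim, the maps $\fm_1\to V_0$ and $\fm_2\to V_1$ given by $\xi\mapsto\xi v$ are injective. By (B2),
\[
c(M)\leq\dim\fm_2+\tfrac12\dim\fm_1\leq\dim V_1+\tfrac12\dim V_0=\tfrac12\dim V .
\]

\emph{Step 3: the case of equality.}
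If equality holds, then $\fm_1v=V_0$ and $\fm_2v=V_1$. The element $e^-=d\varphi_1\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$ kills $v$ and maps $V_1$ onto $V_{-1}$, so $[e^-,\fm_2]\,v=V_{-1}$. Thus $\fm v=V$, and $M_\C$ has a dense orbit in $V_\C$.

In particular, $V_\C$ has no non-zero invariant quadratic form. Since it is self-dual, its irreducible constituents are symplectic and pairwise non-isomorphic. By Lemma \ref{l:split}, each of them has a dense orbit under a single simple factor of $M_\C$.

By the classification of Sato and Kimura \cite{SK}, an irreducible representation of a simple group with a dense orbit is, up to duality, one of the following:
\begin{itemize}
\item the standard representation of $\SL_m$ or of $\Sp_{2m}$;
\item the second exterior power of the standard representation of $\SL_{2m+1}$;
\item a half-spin representation of $\mathrm{Spin}_{10}$.
\end{itemize}
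The only self-dual ones are the standard representations of $\Sp_{2m}$, with $m\geq1$. Hence $V_\C$ is an orthogonal sum $\bigoplus V_\sigma$, and $M_\C=\prod\Sp(V_\sigma)$.

It follows that $E=\End_M(V)$ is commutative and consists of self-adjoint elements. It is a field, because the automorphisms of $\C$ permute the $V_\sigma$ transitively. It is totally real, because the simple factors of $M_\C$ are defined over $\R$. The inclusion $M\subset\Res_{E/\Q}\Sp_E(V)$ is an equality over $\C$, hence over $\Q$.
\end{proof}

\subsection{Maximal compact subvarieties}

For $\cA_h$ we have $\mu=h-1$. By Lemma \ref{l:enlarge}, a compact subvariety of $\cA_h$ of smaller dimension is not maximal. This gives the following necessary condition.

\begin{lemma}\label{l:factor}
Every factor of genus $k$ of a maximal compact subvariety $X\subset\cA_g$ has dimension at least $k-1$.
\end{lemma}

\begin{proof}
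A branch of $X$ lies in the product of branches of this factor and of the complementary one. If the first had dimension less than $k-1$, we could enlarge it. The resulting product would be compact and would strictly contain $X$.
\end{proof}

\begin{lemma}\label{l:structure}
Let $X\subset\cA_g$ be a maximal compact subvariety which is not special. Then $X$ is isogenous to $Y\times Z$, where $Z$ is compact and special, and $Y$ is a compact Hodge generic subvariety of dimension $h-1$ of a Hilbert--Siegel subvariety of $\cA_h$, for some $h\geq1$.
\end{lemma}

\begin{proof}
As in the proof of Theorem \ref{t:max}, we have $\wt X=\prod\wt X_i$ with $\dim\wt X_i=\mu(H_i)$. In particular $\wt X_i=D_i$ when $H_i$ is anisotropic. Since $X$ is not special, $H^\der$ has $r\geq1$ isotropic factors $M_1,\dots,M_r$.

By Lemma \ref{l:split}, the spaces $V_{M_i}$ are mutually orthogonal. Let $V_Y$ be their sum, of dimension $2h$, and let $V_Z=V_Y^\perp$. The isotropic factors act trivially on $V_Z$, and the anisotropic ones act trivially on $V_Y$. Hence
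\[
\wt X=\wt Y\times\wt Z\subset\HH(V_Y)\times\HH(V_Z),
\]
with $Y$ compact and $Z$ compact and special. Lemma \ref{l:factor} and Proposition \ref{p:codim} give
\[
h-1\leq\dim Y=\sum_{i=1}^r\big(c(M_i)-1\big)\leq h-r .
\]
So $r=1$ and $c(M_1)=h$, and we are in the case of equality of Proposition \ref{p:codim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:siegel}]
The conditions in (1) are necessary by Lemma \ref{l:factor}. In (2), the decomposition is given by Lemma \ref{l:structure}, and $Z$ is maximal among compact special subvarieties because $X$ is maximal. If $Z_1$ is a factor of genus $k$ of $Z$, then $Y\times Z_1$ is a factor of genus $h+k$ of $X$. Lemma \ref{l:factor} gives $\dim Z_1\geq k$.

For the converse, let $X'$ be a maximal compact subvariety containing $X$, and choose branches $\wt X\subset\wt X'$. It is enough to show that $\dim X\geq\dim X'$.

Suppose that $X$ satisfies the conditions in (1). If $X'$ is special, then $X'=X$. Otherwise, write $\wt X'=\wt Y'\times\wt Z'$ as in Lemma \ref{l:structure}, with $Y'\subset\cA_k$. Let $X_1$ be the factor of $X$ on $V_{Y'}$. The product $\wt X_1\times\wt Z'$ is a branch of a compact special subvariety and contains $\wt X$, so it is equal to $\wt X$. Thus
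\[
\dim X=\dim X_1+\dim Z'\geq k-1+\dim Z'=\dim X' .
\]

Suppose now that $\wt X=\wt Y\times\wt Z\subset\HH(V_Y)\times\HH(V_Z)$ satisfies the conditions in (2). Let $H\subset H'$ be the generic Mumford--Tate groups of $\wt X$ and $\wt X'$. Some $\Q$-simple factor $M$ of $H^\der$ maps onto $\Res_{E/\Q}\Sp_E(V_Y)$. This factor is isotropic, so it has no non-trivial homomorphism to an anisotropic $\Q$-group. It therefore acts trivially on $V_Z$, and $V^M=V_Z$.

Since $M\subset H'^{\,\der}$, the compact subvariety $X'$ is not special. Write $\wt X'=\wt Y'\times\wt Z'$ as in Lemma \ref{l:structure}. For the same reason as before, $M$ acts trivially on $V_{Z'}$. So there are orthogonal decompositions
\[
V_Z=V'\oplus V_{Z'},\qquad V_{Y'}=V_Y\oplus V',
\]
which are stable under $H$. Let $\dim V'=2k$, and let $Z_1$ be the factor of $Z$ on $V'$, or a point if $k=0$. We have $\wt Z\subset\wt Z_1\times\wt Z'$, and equality holds because $Z$ is maximal among compact special subvarieties. Therefore
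\[
\dim X=h-1+\dim Z_1+\dim Z'\geq h+k-1+\dim Z'=\dim X'. \qedhere
\]
\end{proof}

\end{document}
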